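\documentclass[11pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{hyperref}
\hypersetup{colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{appendixlemma}{Lemma}[section]

\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\1}{\mathbf 1}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\diag}{\operatorname{diag}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm i}
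\newcommand{\Sine}{\mathrm{Sine}_1}
\newcommand{\lo}{\mathrm{lo}}
\newcommand{\hi}{\mathrm{hi}}
\newcommand{\proofstep}[1]{\par\medskip\noindent\textbf{#1}\par\smallskip}

\title{Bulk universality for random geometric graphs\\ in fixed dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that random geometric graphs on a sphere of fixed dimension have the
local eigenvalue statistics of the Gaussian orthogonal ensemble.  Take \(n\)
independent uniform points on \(S^{d-1}\) and connect the pairs whose inner
product is above a threshold.  There is an absolute constant \(d_0\) such that
the following holds for every fixed \(d\ge d_0\) and every fixed edge density
\(p\in(0,1)\).  At every energy outside a deterministic set of vanishing
spectral mass, the unfolded eigenvalues of the adjacency matrix converge to the
\(\Sine\) process.  We also prove a local law down to the scale
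\(n^{-1+\eps}\), and show that all but \(o(n)\) eigenvectors have sup-norm at
most \(n^{-1/2+\eps}\), provided \(d\ge d_0(\eps)\).  The matrix is a
deterministic function of \(O(n)\) real random variables.  The proof shows that
the pairs lying close to the threshold act on the resolvent like independent
noise.
\end{abstract}

\section{Introduction}

A random geometric graph records which pairs among \(n\) random points are
close to each other \cite{Penrose}.  In the spherical model
\(\mathcal G(n,d,p)\), the points \(X_1,\dots,X_n\) are independent and uniform
on \(S^{d-1}\).  The pair \(\{i,j\}\) is an edge if \(\ip{X_i}{X_j}\ge\tau\),
where \(\tau\) is tuned so that this event has probability \(p\).

When \(d\) and \(p\) are fixed, the adjacency matrix \(A\) has little in common
with a Wigner matrix.  Its \(\binom n2\) entries are functions of \(n(d-1)\)
real parameters.  It samples a fixed Hilbert--Schmidt kernel, so the empirical
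spectral distribution of \(A/\sqrt n\) collapses to a point mass at zero.  We
show that its eigenvalues nevertheless follow random matrix statistics at the
scale of their spacing, once \(d\) exceeds an absolute constant.

\paragraph{Spectra of geometric graphs}
In growing dimension, Cao and Zhu \cite{CaoZhu} proved the semicircle law for
\(A/\sqrt{np}\) when \(p\to0\), \(np\to\infty\) and \(d=\Omega(np\log(1/p))\).
They asked whether the limiting spectrum can tell \(\mathcal G(n,d,p)\) apart
from the Erd\H{o}s--R\'enyi graph \(\mathcal G(n,p)\).  Global laws for
inner-product kernel matrices in polynomial dimension were obtained in
\cite{DLMY}, and bounds on the extreme eigenvalues of \(A\) in
\cite{FernandezZhu}.  In fixed dimension, the literature describes the largest
eigenvalues \cite{KoltchinskiiGine}, spectral gaps \cite{AABR}, and
fluctuations of linear statistics \cite{HirschNamOtto}.

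These results do not resolve the spacings in the bulk.  Do and Vu \cite{DoVu}
raised the problem of local statistics for random kernel matrices.  Dettmann,
Georgiou and Knight \cite{DGK} found numerically that low-dimensional geometric
graphs can have the level spacings of the Gaussian orthogonal ensemble (GOE).
In very high dimension, GOE statistics are inherited from \(\mathcal G(n,p)\)
\cite{HLY,LSY}, because the two graphs are close in total variation.  This
happens for \(d\gg n^3\) when \(p\) is fixed \cite{BDER}, and for
\(d\gg(np\log(1/p))^3\) in sparse graphs of polynomial degree \cite{DMSWX}.
Our subject is the opposite regime:
\begin{center}
\textit{Does \(\mathcal G(n,d,p)\) have GOE eigenvalue statistics\\ when the
dimension does not grow at all?}
\end{center}

Theorem~\ref{thm:universality} gives a positive answer for every large enough
fixed dimension and every fixed density.  Some condition on \(d\) is needed.
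On the circle, a positive fraction of the pairs of consecutive points have the
same closed neighborhood, so \(-1\) is an eigenvalue of multiplicity of order
\(n\).

\paragraph{Universality without independent entries}
Bulk universality is known for Wigner matrices and sparse random graphs
\cite{ErdosYau,HLY}.  It was recently proved for random regular graphs of fixed
degree \cite{HeHuangWang,OpenAI} and for polynomials in Wigner matrices
\cite{GuionnetHuangWang}.  Local laws are also known for sample covariance
matrices with strongly dependent coordinates \cite{FMPW}.  Proofs of this kind
rely on independent entries, on switchings, or on the concentration of
quadratic forms in a row.  In our model a whole row is determined by one point
of \(S^{d-1}\), and nearby points give nearly equal rows.  We are not aware of
an earlier proof of GOE statistics, or of a local law on almost microscopic
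scales, for a geometric graph in fixed dimension.

\section{Main results}\label{sec:main}

Fix \(d\) and \(p\in(0,1)\), and let \(\tau\in(-1,1)\) satisfy
\(\Pp\{\ip{X_1}{X_2}\ge\tau\}=p\).  Put
\[
 A_{ij}=\1_{\{\ip{X_i}{X_j}\ge\tau\}}\1_{\{i\ne j\}},\qquad
 M_n=\frac{A}{\sqrt n},\qquad
 m_n(z)=\frac1n\Tr(M_n-z)^{-1}.
\]
Let \(\lambda_1\le\dots\le\lambda_n\) be the eigenvalues of \(M_n\).  For a
small constant \(\eps>0\), we unfold the spectrum by the deterministic
probability density
\[
 \varrho_n(E)=\frac1\pi\,\E\Im m_n(E+\ii n^{-\eps}).
\]
This is the expected density of states, smoothed at scale \(n^{-\eps}\).  We do
not need a formula for it.  Below, \(\eps_0>0\) is a small absolute constant.

\begin{theorem}[Local law and delocalization]\label{thm:local}
For every \(\eps\in(0,\eps_0]\) there is \(\theta\in(0,\eps)\) with the
following property.  Define the bulk by
\(\mathcal B_n=\{E:\varrho_n(E)\ge n^{-\theta}\}\).  Let \(D>0\),
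\(d\ge d_0(\eps,D)\) and \(p\in(0,1)\) be fixed.  For large \(n\), with
probability at least \(1-n^{-D}\):
\begin{enumerate}
\item For all \(E\in\mathcal B_n\) and \(n^{-1+\eps}\le\eta\le n^{-\eps}\),
\[
 \left|\frac{\Im m_n(E+\ii\eta)}{\pi\varrho_n(E)}-1\right|\le n^{-\eps/100}.
\]
\item Every unit eigenvector \(\psi\) of \(M_n\) with eigenvalue in
\(\mathcal B_n\) satisfies \(\|\psi\|_\infty\le n^{-1/2+\eps}\).
\end{enumerate}
The expected number of eigenvalues outside \(\mathcal B_n\) is
\(O(n^{1-\theta/2})\), and \(\int_{\mathcal B_n}\varrho_n\to1\).
\end{theorem}

Our principal result is the next theorem.  We write \(\Sine\) for the limiting
bulk point process of the GOE, normalized to have intensity one.

\begin{theorem}[Bulk universality]\label{thm:universality}
Let \(\eps\in(0,\eps_0]\), \(d\ge d_0(\eps)\) and \(p\in(0,1)\) be fixed.
\begin{enumerate}
\item There are deterministic sets \(\mathcal E_n\subseteq\mathcal B_n\) with
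\(\int_{\mathcal E_n}\varrho_n\to1\) such that, for every sequence
\(E_n\in\mathcal E_n\),
\[
 \sum_{i=1}^n\delta_{n\varrho_n(E_n)(\lambda_i-E_n)}\longrightarrow\Sine
 \qquad\text{in distribution.}
\]
\item For every \(k\ge1\) and every bounded continuous \(\Phi:\R^k\to\R\),
\[
 \E\,\frac1n\sum_{i=1}^{n-k}
 \Phi\Bigl(\bigl(n\varrho_n(\lambda_i)(\lambda_{i+j}-\lambda_{i+j-1})\bigr)_{j=1}^k\Bigr)
 \longrightarrow\E\,\Phi(\mathsf s_1,\dots,\mathsf s_k),
\]
where \(\mathsf s_1,\dots,\mathsf s_k\) are consecutive gaps of \(\Sine\) under
its Palm law.
\end{enumerate}
\end{theorem}

Taking \(\eps=\eps_0\) gives an absolute constant \(d_0\).  The second
assertion shows in particular that the ratio of two consecutive gaps of \(A\),
at a uniformly chosen index, has the GOE limit.  That statement involves no
unfolding.

The constant \(d_0\) from our proof is large, and we do not compute it.  The
theorems do not cover \(d=3\), densities that decay polynomially in \(n\), or
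the exceptional energies outside \(\mathcal E_n\).

\paragraph{Technical overview}
The source of randomness is the discontinuity of the kernel.  Let \(v\) be a
function that oscillates in a shell of width \(n^{-\theta}\) around \(\tau\),
and let \(V\) be its kernel matrix.  If \(d\) is large compared with
\(1/\theta\), each entry in a row of \(V\) is almost centered given a large
bounded number of the others.  This yields a concentration bound for bilinear
forms in a row of \(V\) and a row of \(A\) (Lemma~\ref{lem:row}).  The smooth
part of the row of \(A\) is not small and does not concentrate.  We control it
by observing that, as the point moves in a small cap, it stays near a subspace
of bounded dimension.

As a consequence, subtracting \(sV\) from the matrix acts on resolvent traces
like removing Gaussian noise supported on the shell.  Following the
characteristics of this flow transports information from almost macroscopic
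scales, where bounded differences apply, down to \(n^{-1+\eps}\).  The same
flow shows that most eigenvectors are equidistributed on the sphere.  For
universality we use a much thinner shell, in which exact integration by parts
is available.  It lets us trade part of the jump of the kernel for Gaussian
noise, and equidistribution lets us replace that noise by a GOE matrix.

Several ingredients come from earlier work.  The overall plan is the three-step
strategy described in \cite{ErdosYau}, and its dynamical input is the theorem
of Landon, Sosoe and Yau \cite{LSY}.  Characteristics were used to prove local
laws in \cite{HuangLandon,vSW}, and for products of resolvents in \cite{CES}.
Passing from a variance profile to the GOE through eigenvector equidistribution
is an idea from random band matrices \cite{BEYY,XYYY}.  The norm bound in
Appendix~\ref{sec:appendix} follows the decoupling method of
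\cite{KRM,FernandezZhu}.

\paragraph{Organization of the paper}
Section~\ref{sec:noise} develops the row estimate and the flow.
Theorems~\ref{thm:local} and~\ref{thm:universality} are proved in
Sections~\ref{sec:local} and~\ref{sec:universality}.
Appendix~\ref{sec:appendix} lists the facts on spherical harmonics that we use
and proves the norm bound.

\paragraph{Notation}
We choose \(\eps\) first, then \(\theta\) small in terms of \(\eps\), and then
\(d\).  Put
\[
 \Delta=n^{-\theta},\qquad \eta_1=n^{-\eps},\qquad \eta_2=n^{-1/20}.
\]
The letter \(C\) denotes an absolute constant that may change between
occurrences.  The constant \(c>0\) and those in \(O(\cdot)\) may depend on all
fixed parameters.  Bounded and logarithmic factors are absorbed into
\(\Delta^{-C}\).  An event holds \emph{with high probability} if, for any given
\(D\), it has probability at least \(1-n^{-D}\) once \(d\ge d_0(\eps,D)\).
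Union bounds over \(n^C\) events are thus harmless, and exceptional events are
negligible in expectations of quantities bounded by \(n^C\).

Write \(u_{ij}=\ip{X_i}{X_j}\), and let \(\nu\) be the law of \(u_{12}\), with
density \(\varphi\).  The space \(\mathcal H_l\) of spherical harmonics of
degree \(l\) has dimension \(N_l\) and zonal polynomial \(P_l\), with
\(P_l(1)=1\).  For \(x,y\in\mathbb C^n\) and an \(n\times n\) matrix \(B\), set
\(\ip xy_n=n^{-1}\sum_ix_iy_i\), \(\|x\|_n^2=n^{-1}\sum_i|x_i|^2\) and
\(\av B=n^{-1}\Tr B\).  A real function \(Y\) on the sphere is identified with
the vector \((Y(X_i))_i\) and with the corresponding diagonal matrix.  Finally,
\(W\) is a GOE matrix with \(\E W_{ij}^2=(1+\delta_{ij})/n\), independent of
the points.

\section{The threshold as a source of noise}\label{sec:noise}

The comparison argument will require small perturbations of \(M_n\), so we
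include them from the start.

\begin{definition}[Admissible matrices]
A matrix is \emph{admissible} if it has the form
\[
 H=n^{-1/2}\bigl(f(u_{ij})\1_{\{i\ne j\}}\bigr)_{i,j}+\sqrt t\,W,
\]
where \(0\le t\le n^{-1/2}\), \(|f|\le2\), and \(f(u)=\1_{\{u\ge\tau\}}\)
whenever \(|u-\tau|>n^{-1/2}\).
\end{definition}

All estimates are uniform over admissible \(H\).  Call a function \(b\)
\emph{\(\delta\)-oscillating} if it is supported in \(|u-\tau|\le2\delta\), is
bounded by \(O(1/\delta)\), and satisfies \(\int b(u)u^j\,du=0\) for
\(0\le j\le10d\).  Fix \(v_0\in C_c^\infty(-1,1)\) with these vanishing moments
and with \(\int_0^1v_0=1\).  Define
\[
 v(u)=\frac1{\Delta\varphi(\tau)}\,v_0\Bigl(\frac{u-\tau}\Delta\Bigr),\qquad
 V=n^{-1/2}(v(u_{ij}))_{i,j},\qquad H_s=H-sV,\qquad 0\le s\le s_*:=\Delta^2.
\]
Let \(f_\lo\) be the convolution of \(f\) with a smooth mollifier of width
\(\Delta_0=\Delta^{1/8}\) whose moments of orders \(1,\dots,10d+1\) vanish, and
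let \(f_\hi=f-f_\lo\).  Then \(v\) is \(\Delta\)-oscillating, \(f_\hi\) is
bounded and \(\Delta_0\)-oscillating, and \(|f_\lo^{(j)}|=O(\Delta_0^{-j})\).

The role of a variance profile is played by
\[
 k_s=v\,(f_\hi-sv),\qquad S=S(s)=n^{-1}(k_s(u_{ij}))_{i,j},\qquad
 \mu_l=\mu_l(s)=\int k_sP_l\,d\nu .
\]
We have \(\int vf\,d\nu=1+o(1)\), \(\int vf_\lo\,d\nu=o(1)\) and
\(s\int v^2d\nu=o(1)\).  Thus the signed measures \(k_s\,d\nu\) have bounded
total variation and concentrate at \(\tau\), with total mass \(1+o(1)\).  By
\eqref{eq:gegenbauer},
\begin{equation}\label{eq:mu}
 \mu_0=1+o(1),\qquad \sup_{l\ge1}|\mu_l|\le1-c,\qquad
 |\mu_l|=O(l^{-(d-2)/2}).
\end{equation}

\subsection{The row estimate}

For a subspace \(U\subset\R^d\), let \(\Pi_U\) be the conditional expectation
on \(L^2(S^{d-1})\) given the orthogonal projection of the point onto \(U\).

\begin{lemma}[Approximate conditional centering]\label{lem:centering}
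Let \(d\ge20\), \(\dim U\le d/10\), and let \(X\) be uniform on \(S^{d-1}\).
If \(b\) is \(\delta\)-oscillating and \(\delta\) is small, then
\(\E\|\Pi_U\,b(\ip{\cdot}{X})\|_2^2\le\delta^{d/2}\).
\end{lemma}

\begin{proof}
The operator \(\Pi_U\) averages over the rotations that fix \(U\) pointwise, so
it preserves each \(\mathcal H_l\).  The space \(\Pi_U\mathcal H_l\) consists of
polynomials of degree at most \(l\) in \(\dim U\) variables.  Its dimension is
therefore \(O(l^{d/10})\).  With \(\hat b_l=\int bP_l\,d\nu\), the addition
formula gives
\[
 \E\|\Pi_U\,b(\ip\cdot X)\|_2^2=\sum_l\hat b_l^2\,\dim\Pi_U\mathcal H_l .
\]
Let \(l_0=\delta^{-3/4}\).  For \(l\le l_0\), Taylor expansion of
\(P_l\varphi\) at \(\tau\) and \eqref{eq:gegenbauer} give
\(\hat b_l=O((l_0\delta)^{10d})\).  These terms contribute
\(O(l_0^d\delta^{5d})\).  Since
\(\sum_l\hat b_l^2N_l=\int b^2d\nu=O(1/\delta)\) and \(N_l\asymp l^{d-2}\), the
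remaining terms contribute \(O(\delta^{-1}l_0^{2-9d/10})\).  Both contributions
are \(o(\delta^{d/2})\).
\end{proof}

Fix a vertex \(a\).  Let \(h\) and \(y\) be the \(a\)th rows of \(H_s\) and
\(V\), with the \(a\)th entry set to zero.  Let \(\mathcal F_a\) be generated
by \((X_j)_{j\ne a}\) and \((W_{jk})_{j,k\ne a}\).

\begin{lemma}[Row estimate]\label{lem:row}
For every \(\mathcal F_a\)-measurable complex matrix \(B\), with high
probability,
\begin{align}
 \|By\|&\le\Delta^{-C}\frac{\|B\|_F}{\sqrt n},\label{eq:row1}\\
 \Bigl|y^\top Bh-\sum_jS_{aj}B_{jj}\Bigr|
 &\le\Delta^{-C}\Bigl(\frac{\|B\|_F}n+\frac{\|Bh\|}{\sqrt n}\Bigr).
 \label{eq:row2}
\end{align}
\end{lemma}

\begin{proof}
Write \(x=X_a\) and \(h=h_\lo+w\), where, for \(j\ne a\),
\[
 (h_\lo)_j=n^{-1/2}f_\lo(\ip x{X_j}),\qquad
 w_j=n^{-1/2}(f_\hi-sv)(\ip x{X_j})+\sqrt t\,W_{aj}.
\]
The entries of \(y\) and \(w\) have conditional \(L^r\) norms
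\(O(\Delta^{-1}n^{-1/2})\) for every fixed \(r\).  Let \(q\) be an integer,
large in terms of \(\theta\) and \(D\), and let \(d\) be large in terms of
\(q\) and \(\theta\).

\proofstep{Step 1: The oscillating parts.}
Apply Lemma~\ref{lem:centering}, Markov's inequality and a union bound.  With
high probability,
\begin{equation}\label{eq:centered}
 \|\Pi_U\,b(\ip\cdot{X_j})\|_2\le\delta^{d/5}
\end{equation}
for \((b,\delta)=(v,\Delta)\) and \((f_\hi,\Delta_0)\), for all \(j\ne a\), and
for all \(U\) spanned by at most \(4q\) points \(X_k\) with
\(k\notin\{a,j\}\).  Consider a product of at most \(4q\) entries of \(y\) and
\(w\) in which some index \(j\) occurs exactly once.  The other factors depend
on \(x\) only through its projection onto such a \(U\), and \(W_{aj}\) is
centered and independent of them.  By \eqref{eq:centered}, the product has
conditional expectation \(O(\Delta^{d/40})\le n^{-10q}\) given
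\(\mathcal F_a\).

Let \(y',y''\in\{y,w\}\), and expand the \(2q\)th absolute moment of
\(\sum_{j\ne k}y'_jB_{jk}y''_k\).  Terms with an index that occurs once are
negligible.  The sum of \(\prod_{r=1}^{2q}|B_{j_rk_r}|\) over all other terms
is \(O(\|B\|_F^{2q})\).  Indeed, it is at most
\(\E(\sum_{j\ne k}|B_{jk}|\zeta_j\zeta_k)^{2q}\) for independent centered
exponential variables \(\zeta_j\), whose moments of order at least two are at
least one, and the usual moment bound for quadratic forms in independent
variables applies \cite{ErdosYau}.  By Markov's inequality, with high
probability,
\begin{equation}\label{eq:offdiag}
 \Bigl|\sum_{j\ne k}y'_jB_{jk}y''_k\Bigr|\le\Delta^{-3}\|B\|_F/n .
\end{equation}
Applied to \(B^*B\), this gives \eqref{eq:row1}, and the same bound for
\(\|Bw\|\).  The diagonal part of \(y^\top Bw\) is \(\sum_jS_{aj}B_{jj}\) plus a
conditionally Gaussian term of size \(O(\Delta^{-1}\|B\|_F/n)\).  It remains to
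bound \(y^\top Bh_\lo\).

\proofstep{Step 2: The smooth part.}
Generate \(x\) by first choosing a uniform point \(x_0\), independent of
\(\mathcal F_a\), and then choosing \(x\) uniformly in the cap of radius
\(\Delta^{1/4}\) around \(x_0\).  Expand \(h_\lo\) in powers of \(x-x_0\).  Each
order gains a factor \(\Delta^{1/4}/\Delta_0=\Delta^{1/8}\).  Hence
\(h_\lo=h'+O(n^{-2})\) in Euclidean norm, where \(h'\) lies in a subspace
\(\mathcal K\) of dimension \(O(1)\) determined by \(x_0\) and
\(\mathcal F_a\).

The conditional density of \(x\) given \(x_0\) is a function of
\(\ip x{x_0}\), with \(L^2\) norm \(O(\Delta^{-d/8})\).  The bound
\eqref{eq:centered} for \(b=v\) still holds with high probability if \(x_0\) is
added to the spanning set of \(U\).  Therefore a product of entries of \(y\) in
which an index occurs once has expectation
\(O(\Delta^{d/5-d/8})\le n^{-10q}\), given \(\mathcal F_a\) and \(x_0\).  The
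moment argument of Step~1 now gives \(|y^\top e|\le\Delta^{-2}n^{-1/2}\) with
high probability, for each vector \(e\) in an orthonormal basis of the complex
span of \(B\mathcal K\).  Thus
\[
 |y^\top Bh'|\le\Delta^{-3}n^{-1/2}\|Bh'\|,\qquad
 \|Bh'\|\le\|Bh\|+\|Bw\|+O(n^{-2}\|B\|).
\]
Together with the bound on \(\|Bw\|\), this proves \eqref{eq:row2}.
\end{proof}

\subsection{Resolvent identities}

For \(z=E+\ii\eta\), put
\[
 G=(H_s-z)^{-1},\qquad g=\diag G\in\mathbb C^n,\qquad m=\av G,\qquad
 \Gamma=1+\|g\|_\infty .
\]
We consider \(0\le s\le s_*\), \(|z|\le n\) and \(\eta\ge1/n\).  The quantities
below are Lipschitz in \((s,z)\) with constant \(n^C\).  Applying
Lemma~\ref{lem:row} on a fine net, we may therefore assume that its
consequences hold for all such \((s,z)\) simultaneously.

Let \(G'\) be the resolvent with vertex \(a\) removed, padded with a zero row
and column.  The Schur complement formula and the Ward identity give
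\begin{equation}\label{eq:schur}
 G=G'+g_a\,rr^\top,\quad r=e_a-G'h,\quad
 \Im\frac{-1}{g_a}=\eta+h^\top(\Im G')h,\quad
 \|Ge_a\|^2=\frac{\Im g_a}\eta .
\end{equation}
In particular \(Ge_a=g_ar\), and the trace norm satisfies
\begin{equation}\label{eq:nuclear}
 \|G-G'\|_{S^1}=\|Ge_a\|^2/|g_a|\le1/\eta .
\end{equation}

\begin{lemma}[A priori bound]\label{lem:apriori}
With high probability, the following holds whenever \(\eta\ge n^{-1+\eps}\).
If \(\Im m\ge\Delta\) and \((S\Im g)_a\ge\frac12\Im m\) for all \(a\), then
\(\Gamma\le\Delta^{-C}\).
\end{lemma}

\begin{proof}
Let \(\rho=\Im m\), \(P=\Im G'\) and \(\gamma=h^\top Ph\).  By
\eqref{eq:nuclear}, \(\sum_jS_{aj}P_{jj}\ge\rho/3\) and \(\Tr P\le2n\rho\).
Hence \(\|P\|_F^2\le\|G'\|_F^2\le2n\rho/\eta\).  Also
\(\|Ph\|^2\le\gamma/\eta\).  By \eqref{eq:row1},
\(y^\top Py=\eta\|G'y\|^2\le\Delta^{-C}\rho\).  Now \eqref{eq:row2} and the
Cauchy--Schwarz inequality for \(P\) give
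\[
 \frac\rho3\le\Delta^{-C}\Bigl(\sqrt{\rho\gamma}
 +\sqrt{\frac{\rho}{n\eta}}+\sqrt{\frac\gamma{n\eta}}\Bigr).
\]
Since \(n\eta\ge n^\eps\) and \(\theta\) is small, it follows that
\(\gamma\ge\Delta^C\rho\).  By \eqref{eq:schur}, \(|g_a|\le1/\gamma\).
\end{proof}

A \emph{test vector} is either a deterministic bounded real function on the
sphere evaluated at the points, or a row of \(nS(s')\) for a fixed \(s'\).  Put
\(\mathcal R=\Delta^{-C}\Gamma^2(n\eta)^{-1/2}\).

\begin{lemma}[Traces against \(V\)]\label{lem:chain}
Let \(\ell\le3\) and \(G_1,\dots,G_\ell\in\{G,\bar G\}\), and let \(Y_j\) be
multiples of test vectors with \(\|Y_j\|_\infty\le1\).  Suppose that the
\(Y_j\) are all deterministic functions, or that \(\ell=2\).  Write
\(G_{[j,k]}=G_jY_jG_{j+1}\cdots Y_{k-1}G_k\).  With high probability,
\[
 \av{VG_{[1,\ell]}}
 =-\sum_{k=1}^\ell\bigl\langle\diag G_{[k,\ell]},\,S\diag G_{[1,k]}\bigr\rangle_n
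 +O(\mathcal R\,\eta^{1-\ell}).
\]
\end{lemma}

\begin{proof}
Substitute \eqref{eq:schur} in \(G_{[1,\ell]}e_a\) and group the terms by the
first occurrence of the rank-one part.  This gives the exact identity
\[
 (VG_{[1,\ell]})_{aa}=-\sum_{k=1}^\ell(y^\top B_kh)\,(G_{[k,\ell]})_{aa},
 \qquad B_k=G_1'Y_1\cdots Y_{k-1}G_k' .
\]
Apply \eqref{eq:row2} to \(B_k\).  By \eqref{eq:schur} and \eqref{eq:nuclear},
\[
 |(G_{[k,\ell]})_{aa}|\le|g_a|\eta^{k-\ell},\qquad
 \frac{\|B_k\|_F}n\le\eta^{1-k}\sqrt{\frac{2\Gamma}{n\eta}},\qquad
 |g_a|\frac{\|B_kh\|}{\sqrt n}\le\eta^{1-k}\sqrt{\frac\Gamma{n\eta}} .
\]
By \eqref{eq:nuclear}, replacing \(B_k\) with \(G_{[1,k]}\) in
\(\sum_jS_{aj}(B_k)_{jj}\) costs at most \(\Delta^{-C}\eta^{-k}/n\).  Averaging
over \(a\) proves the claim.  If \(Y_1\) is the \(b\)th row of \(nS(s')\), then
\(B_k\) is \(\mathcal F_a\)-measurable for all \(a\ne b\).  The single term
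\(a=b\) contributes \(O(\mathcal R\eta^{1-\ell})\) to both sides, by
\(\|Ge_b\|^2\le\Gamma/\eta\).
\end{proof}

Write \(G^+=G\), \(G^-=\bar G\) and \(K^\pm_{ij}=G_{ij}G^\pm_{ij}\).  Then
\(K^\pm Y=\diag(GYG^\pm)\), and \(\|K^\pm\|\le\Gamma/\eta\) by the Ward
identity.

\begin{proposition}[Flow equations]\label{prop:flow}
Let \(z=z_s\) solve \(\dot z_s=2\mu_0\mathfrak a_s\) for a continuous function
\(\mathfrak a_s\), and put \(\xi=Sg-\mu_0\mathfrak a_s\1\).  With high
probability,
\begin{align}
 \frac d{ds}\ip Yg_n&=-2\ip Y{K^+\xi}_n
 +O\Bigl(\frac{\mathcal R\|Y\|_\infty}\eta\Bigr),\label{eq:flow1}\\
 \frac d{ds}\ip{Y'}{K^\pm Y}_n&=-2\ip{K^\pm Y'}{SK^\pm Y}_n
 +O\Bigl(\frac{\Gamma\|\xi\|_\infty\|Y\|_n\|Y'\|_n}{\eta^2}\Bigr)
 +O\Bigl(\frac{\mathcal R\|Y\|_\infty\|Y'\|_\infty}{\eta^2}\Bigr).
 \label{eq:flow2}
\end{align}
In \eqref{eq:flow1}, \(Y\) is any given test vector.  In \eqref{eq:flow2},
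\(Y\) and \(Y'\) are given deterministic functions.  The first error in
\eqref{eq:flow2} is bilinear in \((Y,Y')\), and its bound holds for all
vectors.
\end{proposition}

\begin{proof}
We have \(\frac d{ds}G=G(V+\dot z)G\).  The derivative in \eqref{eq:flow1} is
\(\av{VGYG}+\dot z\av{GYG}\).  By Lemma~\ref{lem:chain}, the first summand is
\(-2\ip{K^+Y}{Sg}_n\) up to the stated error.

The derivative in \eqref{eq:flow2} consists of two chains with \(\ell=3\).  In
each, the term \(k=2\) of Lemma~\ref{lem:chain} is
\(-\ip{K^\pm Y'}{SK^\pm Y}_n\).  The terms \(k=1,3\) combine with the
\(\dot z\) term to give \(-2\av{\xi\,GYG^\pm Y'G}\), or the analogous
expression with \(G^\pm\) in the outer positions.  These are bounded using
\(\|GY\|_F^2\le n\Gamma\|Y\|_n^2/\eta\) and \(\|G\|\le1/\eta\).
\end{proof}

\subsection{Almost macroscopic scales}

Replacing the data \((X_a,(W_{ab})_{b\le a})\) changes only row and column
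\(a\) of \(H_s\).  By \eqref{eq:nuclear} and McDiarmid's inequality, for
deterministic functions \(Y,Y'\), with high probability,
\begin{equation}\label{eq:conc}
\begin{aligned}
 |\ip Yg_n-\E\ip Yg_n|&\le\Delta^{-1}\|Y\|_\infty\eta^{-1}n^{-1/2},\\
 |\ip{Y'}{K^\pm Y}_n-\E\ip{Y'}{K^\pm Y}_n|
 &\le\Delta^{-1}\|Y\|_\infty\|Y'\|_\infty\eta^{-2}n^{-1/2}.
\end{aligned}
\end{equation}
The same bounds hold for the test function \(k_s(\ip{X_a}\cdot)\), with the
expectation computed for a frozen value of \(X_a\).  To see this, replace
vertex \(a\) in the matrix by an independent copy.

Let \(\bar m=\bar m(s,z)=\E m\) and
\(T_l^\pm=n^{-1}\E\sum_{i,j}K^\pm_{ij}P_l(u_{ij})\).  By rotation invariance
and the Funk--Hecke formula,
\begin{equation}\label{eq:symmetry}
 \E\ip Yg_n=\bar m\int Y,\qquad
 \E\ip{Y'}{K^\pm Y}_n=T_l^\pm\int YY'\quad\text{for }Y\in\mathcal H_l .
\end{equation}
Moreover \(T_0^+=\partial_z\bar m\) and
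\(|T_l^\pm|\le T_0^-=\Im\bar m/\eta\).  Put \(L_*=n^{1/(1000d)}\).  The
harmonics of degree at most \(L_*\) span a space of dimension at most
\(n^{1/1000}\).  If such a harmonic has \(L^2\) norm one, then
\(\|Y\|_\infty^2\le n^{1/1000}\).

\begin{proposition}\label{prop:macro}
Let \(s\le s_*/2\), \(|E|\le\sqrt n\) and \(\eta_2\le\eta\le1\).  Then:
\begin{enumerate}
\item \(|\bar m|\le\Delta^{-C}\) and
\(\partial_s\bar m=-2\mu_0\bar m\,\partial_z\bar m+O(n^{-1/5})\);
\item \(|T_l^\pm|\le\Delta^{-C}\) for \(1\le l\le L_*\);
\item \(|\partial_z\bar m|\le\Delta^{-C}\) if \(\Im\bar m\ge\Delta\).
\end{enumerate}
\end{proposition}

\begin{proof}
Follow the deterministic curve \(\dot z=2\mu_0\bar m\) from time \(s\) to time
\(s_*\).  Its height \(\eta\) increases and stays below \(2\), and
\(\Gamma\le3/\eta\).  Let \(Y\in\mathcal H_l\) be normalized, with
\(0\le l\le L_*\).  By \eqref{eq:conc} and \eqref{eq:symmetry},
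\[
 \|\xi\|_\infty\le\Delta^{-C}\eta^{-1}n^{-1/2},\qquad
 \|SK^\pm Y-\mu_lT_l^\pm Y\|_\infty\le\Delta^{-C}\|Y\|_\infty\eta^{-2}n^{-1/2}.
\]
Take expectations in Proposition~\ref{prop:flow}.  All errors are at most
\(\Delta^{-C}n^{1/1000}\eta_2^{-9/2}n^{-1/2}\le n^{-1/5}\).  Along the curve we
obtain
\begin{equation}\label{eq:riccati}
 \frac d{ds}\bar m=O(n^{-1/5}),\qquad
 \frac d{ds}T_l^\pm=-2\mu_l(T_l^\pm)^2+O(n^{-1/5}).
\end{equation}
The first equation is the identity in (1).

Mark values at time \(s_*\) by a star, and let
\(t_l(s')=2\int_{s'}^{s_*}\mu_l\).  Note that \(t_0(s)\ge s_*/2\).  Since
\(\eta_2\gg n^{-1/5}\), the first equation in \eqref{eq:riccati} gives
\(\eta_*\ge t_0(s)\Im\bar m_*\).  Equivalently,
\begin{equation}\label{eq:subord}
 t_0(s)\,T^-_{0*}\le1 .
\end{equation}
In particular \(|\bar m_*|^2\le T^-_{0*}\le2/s_*\), which completes (1).

Write \(T=T_l^\pm\) and \(Q=T(1-t_lT_*)-T_*\).  Then \(Q_*=0\), and
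\eqref{eq:riccati} and \eqref{eq:subord} give
\(\dot Q=-2\mu_lTQ+O(n^{-1/5})\).  Since
\(2|\mu_lT|\le2\mu_0T_0^-=\dot\eta/\eta\), Gr\"onwall's inequality yields
\(Q=O(n^{-1/5}/\eta_2)=o(1)\).  Therefore, at time \(s\),
\[
 |T|\le\frac{2/s_*+1}{|1-t_lT_*|}.
\]
For \(l\ge1\), the denominator is at least \(c\) by \eqref{eq:mu} and
\eqref{eq:subord}.  This proves (2).  For (3), note that
\(\Re T_0^+=T_0^--2\E\av{(\Im G)^2}\le T_0^--2(\Im\bar m)^2\).  Hence
\(\Re(1-t_0T^+_{0*})\ge2t_0(\Im\bar m_*)^2\ge\Delta^C\).
\end{proof}

\begin{corollary}[Equidistribution of eigenvectors]\label{cor:QE}
Let \((\lambda_\alpha,\psi_\alpha)\) be the eigenpairs of an admissible matrix.
Let \(Y\in\mathcal H_l\) be normalized, with \(1\le l\le L_*\), and put
\(Y_{\alpha\beta}=\psi_\alpha^\top Y\psi_\beta\).  Then
\[
 \E\,\frac1n\sum_{\alpha,\beta:\ |\lambda_\alpha-\lambda_\beta|\le\eta_2}
 Y_{\alpha\beta}^2\le n^{-1/50}.
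\]
\end{corollary}

\begin{proof}
At \(s=0\) and \(\eta=\eta_2\), we have
\[
 \eta\int_\R T_l^-(E+\ii\eta)\,dE
 =\E\,\frac1n\sum_{\alpha,\beta}
 \frac{4\pi\eta^2\,Y_{\alpha\beta}^2}{(\lambda_\alpha-\lambda_\beta)^2+4\eta^2}.
\]
The range \(|E|\le\eta^{-1/3}\) contributes at most \(\Delta^{-C}\eta^{2/3}\) to
the left side, by Proposition~\ref{prop:macro}.  On the complement, use
\(\eta|T_l^-|\le\Im\bar m\) and \(\E\av{H^2}=O(1)\) to get \(O(\eta^{2/3})\).
Since \(\eta^{2/3}=n^{-1/30}\), the claim follows.
\end{proof}

\section{Proof of Theorem~\ref{thm:local}}\label{sec:local}

We prove the local law for every admissible matrix.  The bulk
\(\mathcal B_n\) is still the one defined by \(M_n\).

\begin{proposition}\label{prop:local}
Let \(H\) be admissible and \(E\in\mathcal B_n\), and put
\(\mathfrak m=\E m_n(E+\ii\eta_1)\).  With high probability, for all \(z\) with
\(|\Re z-E|\le\eta_1\) and \(n^{-1+\eps}\le\Im z\le\eta_1\),
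\[
 |\av{(H-z)^{-1}}-\mathfrak m|\le n^{-\eps/75},\qquad
 \max_a|(H-z)^{-1}_{aa}|\le\Delta^{-C}.
\]
\end{proposition}

\begin{proof}
We have \(\Im\mathfrak m\ge\pi\Delta\).  Since \(\av{M_n^2}\le1\), this forces
\(|E|\le n^\eps\).  As \(\E\av{(H-M_n)^2}=O(n^{-1/2})\), the resolvent identity
gives \(\bar m(0,E+\ii\eta_1)=\mathfrak m+O(n^{-1/5})\).  In particular
\(|\mathfrak m|\le\Delta^{-C}\).

\proofstep{Step 1: The characteristic and the low harmonics.}
Use Proposition~\ref{prop:flow} with \(\mathfrak a_s=\mathfrak m\), along
\[
 z_s=z+2\mathfrak m\int_0^s\mu_0,\qquad 0\le s\le s_1:=\eta_1 .
\]
The height \(\eta_s=\Im z_s\) satisfies \(\dot\eta_s\ge\Delta\), so
\begin{equation}\label{eq:integrals}
 \int_s^{s_1}\frac{ds'}{\eta_{s'}}\le\Delta^{-C},\qquad
 \int_s^{s_1}\frac{ds'}{\eta_{s'}^2}\le\frac{\Delta^{-C}}{\eta_s}.
\end{equation}
Put \(\iota=n^{-\eps/50}\) and \(L=\iota^{-3/d}\le L_*\).  Let
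\(Y_1=1,Y_2,\dots,Y_N\) be an orthonormal basis of harmonics of degree at most
\(L\), and let \(l_j\) be the degree of \(Y_j\).  Then \(N\le\iota^{-3}\),
\(\|Y_j\|_\infty^2\le\iota^{-3}\), and \(|\mu_l|\le\iota\) for \(l>L\).  With
high probability, Hoeffding's inequality gives
\(\|\sum_jc_jY_j\|_n\le2\|c\|\) for all \(c\in\mathbb C^N\).  Apply
Lemma~\ref{lem:kernel} at \(s=0\) and \(s=s_1\).  Since \(S\) is affine in
\(s\), for all \(s\le s_1\) we get
\begin{equation}\label{eq:S-split}
 S=\frac1n\sum_{j\le N}\mu_{l_j}Y_jY_j^\top+S',\qquad\|S'\|\le C\iota .
\end{equation}
Define \(\hat g\in\mathbb C^N\), the \(N\times N\) matrix \(\hat K\), and the
control parameter \(\Lambda\) by
\[
 \hat g_j=\ip{Y_j}g_n-\mathfrak m\1_{\{j=1\}},\qquad
 \hat K_{jk}=\ip{Y_j}{K^+Y_k}_n,\qquad
 \Lambda=\|\hat g\|+\eta_s\|\hat K\|+\|\xi\|_\infty .
\]
By \eqref{eq:S-split},
\begin{equation}\label{eq:xi}
 \xi=\sum_j\mu_{l_j}\hat g_jY_j+S'g .
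\end{equation}

\proofstep{Step 2: The estimate at time \(s_1\).}
The segment from \((0,E+\ii\eta_1)\) to \((s_1,z_{s_1})\) has length at most
\(\Delta^{-C}\eta_1\), and its height is at least \(\Delta\eta_1\ge\eta_2\).  By
Proposition~\ref{prop:macro}, \(\bar m\) is \(\Delta^{-C}\)-Lipschitz on this
segment as long as \(\Im\bar m\ge\Delta\).  Hence that inequality persists, and
\(|\bar m(s_1,z_{s_1})-\mathfrak m|\le\Delta^{-C}\eta_1\).

By \eqref{eq:symmetry}, \(\E\hat K\) is diagonal with entries \(T^+_{l_j}\),
which are at most \(\Delta^{-C}\) in modulus by Proposition~\ref{prop:macro}.
Now \eqref{eq:conc} shows that, at time \(s_1\),
\begin{equation}\label{eq:start}
 \Lambda\le\Delta^{-C}\eta_1,\qquad
 \|S(s')g-\mu_0(s')\mathfrak m\1\|_\infty\le\Delta^{-C}\eta_1
 \quad\text{for all }s'\le s_1 .
\end{equation}

\proofstep{Step 3: Propagation to time zero.}
Suppose that \(\Lambda\le\iota^{2/3}\) on an interval \([s,s_1]\).  We show
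that \(\Lambda\le\Delta^{-C}\iota\) there.

The assumption implies the hypotheses of Lemma~\ref{lem:apriori}, so
\(\Gamma\le\Delta^{-C}\).  Since \(n\eta_s\ge n^\eps\), we have
\(\mathcal R\le\Delta^{-C}\iota^{25}\).  The errors containing \(\mathcal R\)
are thus negligible, even after multiplication by
\(N\max_j\|Y_j\|_\infty^2\le\iota^{-6}\).  By \eqref{eq:flow1} and
\eqref{eq:xi},
\[
 \Bigl\|\frac d{ds}\hat g\Bigr\|
 \le C\|\hat K\|\|\hat g\|+\frac{\Delta^{-C}\iota}{\eta_s}
 \le\frac{\Delta^{-C}\iota}{\eta_s}.
\]
So \eqref{eq:integrals} and \eqref{eq:start} give
\(\|\hat g\|\le\Delta^{-C}\iota\).  Then \eqref{eq:xi} gives
\(\|\xi\|_n\le\Delta^{-C}\iota\).

Next apply \eqref{eq:flow1} to a row \(Y\) of \(nS(s')\).  We obtain
\(|\frac d{ds}\ip Yg_n|\le\Delta^{-C}\iota/\eta_s\).  Integrating from \(s'\)
to \(s_1\) and using \eqref{eq:start} yields
\(\|\xi\|_\infty\le\Delta^{-C}\iota\) at every time \(s'\in[s,s_1]\).  Finally,
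\eqref{eq:flow2} and \eqref{eq:S-split} give
\[
 \Bigl\|\frac d{ds}\hat K\Bigr\|
 \le C\|\hat K\|^2+\frac{\Delta^{-C}\iota}{\eta_s^2}
 \le\frac{\Delta^{-C}\iota}{\eta_s^2}.
\]
By \eqref{eq:integrals} and \eqref{eq:start},
\(\eta_s\|\hat K\|\le\Delta^{-C}\iota\).

For \(\theta\) small, \(\Delta^{-C}\iota<\iota^{2/3}\).  By continuity the bound
\(\Lambda\le\iota^{2/3}=n^{-\eps/75}\) holds on all of \([0,s_1]\).  At \(s=0\)
it gives both assertions.
\end{proof}

Apply Proposition~\ref{prop:local} to \(M_n\), on a fine net of
\(\mathcal B_n\).  This gives the first assertion of Theorem~\ref{thm:local}.
The second follows from \(|\psi(a)|^2\le\eta\Im G_{aa}(\lambda+\ii\eta)\) with
\(\eta=n^{-1+\eps}\).

At most \(n\Delta\) eigenvalues lie outside
\(I=[-\Delta^{-1/2},\Delta^{-1/2}]\).  Cover \(I\setminus\mathcal B_n\) by
\(O(\Delta^{-1/2}/\eta_1)\) intervals \([E-\eta_1,E+\eta_1]\) with
\(E\notin\mathcal B_n\).  Each contains on average at most
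\(2\pi n\eta_1\Delta\) eigenvalues.  The expected number of eigenvalues outside
\(\mathcal B_n\) is therefore \(O(n\Delta^{1/2})\).  Likewise,
\(\int_{I\setminus\mathcal B_n}\varrho_n\le2\Delta^{1/2}\) and
\(\int_{I^c}\varrho_n=O(\Delta)\).  This proves Theorem~\ref{thm:local}.

\section{Proof of Theorem~\ref{thm:universality}}\label{sec:universality}

For \(E\in\mathcal B_n\), abbreviate \(\varrho=\varrho_n(E)\in[\Delta,n^\eps]\).
For a nonnegative \(\phi\in C_c^\infty(\R)\), define
\[
 \mathcal N(H)=\Tr\phi\bigl(n\varrho(H-E)\bigr),\qquad F(H)=e^{-\mathcal N(H)}.
\]
The Laplace functionals \(\E F\) determine convergence in distribution of the
rescaled eigenvalue process.

\subsection{Trading the jump for a GOE matrix}

Put \(\upsilon_{ij}=\nu([u_{ij},1])\).  This variable is uniform on \([0,1]\),
and \(A_{ij}=\1_{\{\upsilon_{ij}\le p\}}\) for \(i\ne j\).  Let \(\chi\) be a
smooth nonincreasing function that agrees with \(\1_{[0,p]}\) outside
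\(|\upsilon-p|\le n^{-3}\), with \(|\chi'|=O(n^3)\).  Fix
\(\beta_0\in C_c^\infty(-1,1)\) with \(\beta_0=1\) near \(0\) and
\(\int\beta_0=0\).  Set
\[
 \ell=n^{-9/10},\qquad\beta(\upsilon)=\beta_0\Bigl(\frac{\upsilon-p}\ell\Bigr),
 \qquad\chi_t=\chi-\frac t2\beta',\qquad 0\le t\le t_1:=n^{-1+5\eps},
\]
and define
\[
 M(t)=n^{-1/2}\bigl(\chi_t(\upsilon_{ij})\1_{\{i\ne j\}}\bigr)_{i,j}+\sqrt t\,W .
\]
These matrices are admissible, and \(M(0)=M_n\) with probability \(1-O(1/n)\).

\begin{proposition}[Comparison]\label{prop:comparison}
There are deterministic sets \(\mathcal E_n\subseteq\mathcal B_n\) with
\(\int_{\mathcal E_n}\varrho_n\to1\) such that, for every \(\phi\),
\[
 \sup_{E\in\mathcal E_n}|\E F(M_n)-\E F(M(t_1))|\longrightarrow0 .
\]
\end{proposition}

\begin{proof}
\leavevmode\par
\proofstep{Step 1: Derivatives of the observable.}
Let \((\lambda_\alpha,\psi_\alpha)\) be the eigenpairs of \(M(t)\), and put
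\(r_\alpha=|\lambda_\alpha-E-\ii/n|^{-1}\le n\).  Decomposing dyadically in
\(|\lambda_\alpha-E|\) gives
\[
 r_\alpha\le Cn^{\eps}\Bigl(n^\eps+\sum_\eta
 \Im\frac1{\lambda_\alpha-E-\ii\eta}\Bigr),
\]
where \(\eta\) runs over dyadic numbers in \([n^{-1+\eps},n^{-\eps}]\).  By
Proposition~\ref{prop:local}, with high probability,
\begin{equation}\label{eq:micro}
 \max_i\sum_\alpha r_\alpha\psi_\alpha(i)^2\le n^{3\eps}.
\end{equation}
The Helffer--Sj\"ostrand formula \cite{ErdosYau} reads
\[
 \mathcal N=\frac1{\pi\varrho}\int_{\mathbb C}\bar\partial\tilde\phi(\zeta)\,
 \bigl\langle G\bigl(E+\zeta/(n\varrho)\bigr)\bigr\rangle\,d^2\zeta ,
\]
where \(\tilde\phi\) has compact support and
\(\bar\partial\tilde\phi=O(|\Im\zeta|^{10})\).  On this support,
\(|\lambda_\alpha-E-\zeta/(n\varrho)|^{-1}=O(n^\eps r_\alpha/|\Im\zeta|)\).

Let \(\partial_{ij}\) be the derivative in the symmetric entry \(\{i,j\}\).  By
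\eqref{eq:micro}, all derivatives of \(F\) of order at most three are at most
\(n^{C\eps}\) with high probability.  They are always at most \(n^C\).  For
\(i\ne j\),
\[
 \partial_{ij}\av G=-\frac2n(G^2)_{ij},\qquad
 \partial_{ij}^2\av G=\frac2n\bigl(2(G^2)_{ij}G_{ij}+(G^2)_{ii}G_{jj}+(G^2)_{jj}G_{ii}\bigr).
\]
Hence \(\partial_{ij}^2F\) is an integral of expressions
\begin{equation}\label{eq:types}
 B_{ij}B'_{ij},\qquad B_{ii}B'_{jj},\qquad B_{jj}B'_{ii}
\end{equation}
against a measure of total variation at most \(n^{C\eps}\) that does not depend
on \(i,j\).  Here \(B=\sum_\alpha b_\alpha\psi_\alpha\psi_\alpha^\top\) and
\(B'=\sum_\alpha b'_\alpha\psi_\alpha\psi_\alpha^\top\), with
\(|b_\alpha|\le r_\alpha^2/n\le r_\alpha\) and \(|b'_\alpha|\le r_\alpha\).

\proofstep{Step 2: Integration by parts on the sphere.}
Gaussian integration by parts and exchangeability give
\begin{equation}\label{eq:derivative}
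 \frac d{dt}\E F(M(t))=\frac{n-1}4\,
 \E\bigl[\partial_{12}^2F-\sqrt n\,\beta'(\upsilon_{12})\partial_{12}F\bigr]
 +O(n^{C\eps}).
\end{equation}
In polar coordinates around \(X_2\), the point \(X_1\) is described by the
uniform variable \(\upsilon_{12}\) and an independent direction.  Differentiate
in \(\upsilon_{12}\), with the direction and all other points fixed.  The
derivative of \(\upsilon_{1k}\) is
\[
 c_k=\frac{\varphi(u_{1k})}{\varphi(u_{12})}\,
 \frac{u_{2k}-u_{12}u_{1k}}{1-u_{12}^2}\quad(k\ge3),\qquad c_2=1 .
\]
For \(u_{12}\) and \(u_{1k}\) near \(\tau\), this is a smooth bounded function
of the inner products.  If \(\gamma\) is Lipschitz and supported in
\(|\upsilon-p|\le\ell\), and \(\Psi\) is a smooth function of \(M(t)\), then
\begin{equation}\label{eq:ibp}
 \E[\gamma'(\upsilon_{12})\Psi]=-\frac1{\sqrt n}\sum_{k\ge2}
 \E\bigl[\gamma(\upsilon_{12})\chi_t'(\upsilon_{1k})\,c_k\,\partial_{1k}\Psi\bigr].
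\end{equation}
Note that \(\int|\chi_t'|=O(1)\).

Apply \eqref{eq:ibp} with \(\gamma=\beta\) and \(\Psi=\partial_{12}F\).  Since
\(\int|\beta\chi_t'-\chi'|=O(t/\ell)\), the term \(k=2\) contributes
\[
 \E[\chi'(\upsilon_{12})\partial_{12}^2F]+O(n^{-1/10+C\eps})
\]
to the expectation in \eqref{eq:derivative}.  A term \(k\ge3\) contributes
\(\E[\beta(\upsilon_{12})\chi_t'(\upsilon_{1k})c_k\partial_{1k}\partial_{12}F]\).
Because \(\int\beta=0\), we can write \(\beta=\tilde\beta'\), where
\(\tilde\beta=O(\ell)\) is supported in \(|\upsilon-p|\le\ell\).  Integrate by
parts once more, this time moving \(X_2\) in polar coordinates around \(X_1\).
This motion leaves \(\upsilon_{1k}\) unchanged.  Up to factors \(n^{C\eps}\),
the resulting terms are as follows.
\begin{itemize}
\item The derivative of \(c_k\) gives \(O(\ell^2)\).
\item The entry \(\{1,2\}\) gives \(O(n^{-1/2}\ell)\).
\item Each entry \(\{2,j\}\) with \(j\ge3\) gives \(O(n^{-1/2}\ell^2)\).
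\end{itemize}
For the last bound we use that
\((\upsilon_{12},\upsilon_{1k},\upsilon_{2j})\) has a bounded joint density
near \((p,p,p)\).  The three variables are independent if \(j\ne k\).  If
\(j=k\), the density of the three inner products is proportional to the Gram
determinant raised to the power \((d-4)/2\).  The sum over \(k\ge3\) is
therefore \(O(n^{3/2+C\eps}\ell^2)=O(n^{-3/10+C\eps})\).

Now let \(\omega=(2\ell)^{-1}\1_{\{|\upsilon-p|\le\ell\}}\).  Then
\(\omega+\chi'=\gamma'\) for a function \(\gamma\) supported in
\(|\upsilon-p|\le\ell\), with \(|\gamma|\le1\).  By \eqref{eq:ibp},
\[
 \E[(\omega+\chi')(\upsilon_{12})\,\partial_{12}^2F]
 =O\bigl(n^{-1/2+C\eps}(1+n\ell)\bigr)=O(n^{-2/5+C\eps}).
\]
Combining these estimates and using exchangeability again, we get
\begin{equation}\label{eq:reduced}
 \Bigl|\frac d{dt}\E F(M(t))\Bigr|\le n\,|\E\Xi|+n^{9/10+C\eps},\qquad
 \Xi=\frac1{n^2}\sum_{i\ne j}(\omega(\upsilon_{ij})-1)\,\partial_{ij}^2F .
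\end{equation}

\proofstep{Step 3: The high harmonics of the profile.}
View \(\omega\) as a kernel on the sphere, with eigenvalues \(\hat\omega_l\).
We have \(\hat\omega_0=1\) and \(|\hat\omega_l|\le1\).  Write
\(\omega-1=\omega_\lo+\omega_\hi\), where \(\omega_\lo\) contains the degrees
\(1\le l\le L_*\).  By \eqref{eq:gegenbauer},
\(|\hat\omega_l|=O(n^{-1/3000})\) for \(l>L_*\).  Also
\(\|\omega_\hi\|_2=O(\ell^{-1/2})\) and \(\|\omega_\hi\|_\infty=O(1/\ell)\).
By Lemma~\ref{lem:kernel}, the matrix
\(\Omega=n^{-1}(\omega_\hi(\upsilon_{ij})\1_{\{i\ne j\}})\) has norm
\(O(n^{-1/3000})\) with high probability.  By \eqref{eq:micro},
\begin{align*}
 \frac1n\Bigl|\sum_{i,j}\Omega_{ij}B_{ii}B'_{jj}\Bigr|&\le n^{6\eps}\|\Omega\|,\\
 \frac1n\Bigl|\sum_{i,j}\Omega_{ij}B_{ij}B'_{ij}\Bigr|
 &\le\frac{\|\Omega\|}n\sum_{\alpha,\beta}r_\alpha r_\beta
 \sum_i\psi_\alpha(i)^2\psi_\beta(i)^2\le n^{6\eps}\|\Omega\| .
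\end{align*}
So \(\omega_\hi\) contributes \(O(n^{-1/3000+C\eps})\) to \(\E\Xi\).

\proofstep{Step 4: The low harmonics and the choice of energies.}
Let \(Y\) run over an orthonormal basis of harmonics of degrees
\(1,\dots,L_*\).  There are at most \(n^{1/1000}\) of them.  Expand
\(\omega_\lo\) by the addition formula.  Including the terms \(i=j\) in
\eqref{eq:types} costs at most \(n^{-1/2}\).  It remains to bound the sum over
\(Y\) of
\[
 I_Y=n^{-2}|\Tr(BYB'Y)|,\qquad I_Y'=n^{-2}|\Tr(BY)\Tr(B'Y)| .
\]
Define
\[
 Q_Y(E)=\sum_\alpha\frac{r_\alpha^2}{n^2}
 \sum_{\beta:\ |\lambda_\beta-\lambda_\alpha|\le\eta_2}Y_{\alpha\beta}^2 .
\]
If \(|\lambda_\alpha-\lambda_\beta|>\eta_2\), then
\(r_\alpha r_\beta\le2(r_\alpha+r_\beta)/\eta_2\).  We also have
\(\sum_\beta Y_{\alpha\beta}^2\le\|Y\|_\infty^2\) and
\(\sum_\alpha r_\alpha^2/n^2\le\sum_\alpha r_\alpha/n\le n^{3\eps}\).  Hence
\[
 I_Y\le Q_Y(E)+\frac{4n^{3\eps}\|Y\|_\infty^2}{n\eta_2},\qquad
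 I'_Y\le n^{3\eps}\|Y\|_\infty\sum_\alpha\frac{r_\alpha^2}{n^2}|Y_{\alpha\alpha}|
 \le n^{5\eps}\|Y\|_\infty Q_Y(E)^{1/2}.
\]
Let \(\bar Q(E)=t_1^{-1}\int_0^{t_1}\sum_Y\E Q_Y(E)\,dt\).  Since
\(\int r_\alpha^2\,dE=\pi n\), Corollary~\ref{cor:QE} gives
\(\int\bar Q(E)\,dE\le\pi n^{1/1000-1/50}\).  Define
\[
 \mathcal E_n=\{E\in\mathcal B_n:\bar Q(E)\le n^{-1/100}\}.
\]
This set does not depend on \(\phi\).  The set
\(\mathcal B_n\setminus\mathcal E_n\) has Lebesgue measure
\(O(n^{-9/1000})\), and \(\varrho_n\le n^\eps\).  Thus
\(\int_{\mathcal E_n}\varrho_n\to1\).

For \(E\in\mathcal E_n\), the Cauchy--Schwarz inequality bounds the time
average of the contribution of \(\omega_\lo\) to \(|\E\Xi|\) by
\(n^{C\eps}(n^{1/1000}\bar Q(E)^{1/2}+n^{-1/2})\le n^{-1/250+C\eps}\).
Integrating \eqref{eq:reduced} over \([0,t_1]\) gives
\[
 |\E F(M(t_1))-\E F(M(0))|\le nt_1\,n^{-1/3000+C\eps}.
\]
This tends to zero when \(\eps_0\) is a small enough absolute constant.
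\end{proof}

\subsection{A local form of Dyson Brownian motion universality}

For a symmetric matrix \(U\), write \(m_U(z)=\av{(U-z)^{-1}}\).  Let
\(m_{U,t}\) be the Stieltjes transform solving
\(m_{U,t}(z)=m_U(z+tm_{U,t}(z))\), and let
\(\rho_{U,t}(x)=\pi^{-1}\Im m_{U,t}(x+\ii0)\).  We use the following published
result.

\begin{theorem}[Landon, Sosoe and Yau {\cite[Theorem~2.2]{LSY}}]\label{thm:LSY}
Fix \(\sigma>0\).  Let \(n^{-1+\sigma}\le\eta_0\le n^{-\sigma}\),
\(r\le n^{-\sigma}\) and \(n^\sigma\eta_0\le t\le n^{-\sigma}r^2\).  Let \(U\)
be a deterministic diagonal matrix with \(\|U\|\le n^{O(1)}\).  Suppose that
\(\Im m_U(x+\ii\eta)\) is bounded above and below by positive constants for
\(|x|\le r\) and \(\eta_0\le\eta\le10\).  Then, for \(|x|\le r/2\), every
correlation function of \(U+\sqrt t\,W\) at the energy \(x\), rescaled by
\(n\rho_{U,t}(x)\), has the same vague limit as in the bulk of the GOE.
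\end{theorem}

The correlation functions of \(\Sine\) determine its law, so the rescaled
process also converges in distribution.  Our local law does not give constant
bounds up to \(\eta=10\).  The next lemma removes that requirement.

\begin{lemma}\label{lem:localDBM}
Let \(r=n^{-2\eps}\), \(\eta_0=n^{-1+2\eps}\) and
\(n^{-1+3\eps}\le t\le n^{-1+7\eps}\).  Let \(U\) be a deterministic symmetric
matrix with \(\Im m_U(x+\ii\eta)=\pi+o(1)\), uniformly for \(|x|\le r\) and
\(\eta_0\le\eta\le r\).  Then the eigenvalue process of \(n(U+\sqrt t\,W)\)
converges in distribution to \(\Sine\).
\end{lemma}

\begin{proof}
We may assume that \(U\) is diagonal.  Let \(I=\{i:|U_{ii}|\le r\}\), and let
\(J\) be its complement.  For \(\eta_0\le r'\le r\), the interval \([-r',r']\)
contains \(O(nr')\) eigenvalues of \(U\).

\proofstep{Step 1: Distant eigenvalues only shift the spectrum.}
Let \(H_I=U_I+\sqrt t\,W_{II}\), and condition on \(W_{II}\).  Split \(\R^I\)
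into the spectral subspace \(\mathcal K_1\) of \(H_I\) for
\([-n^{-1/4},n^{-1/4}]\) and its orthogonal complement \(\mathcal K_2\).  With
probability \(1-o(1)\), \(\|\sqrt t\,W\|\le3\sqrt t=o(n^{-1/4})\).  Then
\(\dim\mathcal K_1=O(n^{3/4})\) by Weyl's inequality.

Let \(H'\) be the compression of \(U+\sqrt t\,W\) to
\(\mathcal K_2\oplus\R^J\).  It has no eigenvalue in
\([-n^{-1/4}/2,n^{-1/4}/2]\).  For \(|\lambda|\le n^{-1/2}\), the Schur
complement formula gives
\[
 \bigl[(H'-\lambda)^{-1}\bigr]_{JJ}
 =U_J^{-1}+O\bigl(r^{-2}(\sqrt t+n^{-1/2}+tn^{1/4})\bigr)
 =U_J^{-1}+O(n^{-1/3}).
\]
The space \(\mathcal K_1\) is coupled to the rest only through the block
\(\sqrt t\,W_{1J}\), and \(W_{1J}\) has independent \(N(0,1/n)\) entries.  The
Hanson--Wright inequality and a net on the unit sphere of \(\mathcal K_1\)
show that, with probability \(1-o(1)\),
\[
 \|W_{1J}U_J^{-1}W_{1J}^\top-n^{-1}\Tr U_J^{-1}\|=O(r^{-1}n^{-1/8}).
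\]
Put \(x_U=tn^{-1}\Tr U_J^{-1}\), so that \(|x_U|\le t/r\).  The Schur
complement of \(U+\sqrt t\,W-\lambda\) on \(\mathcal K_1\) is therefore
\(H_I|_{\mathcal K_1}-x_U-\lambda+o(1/n)\), uniformly in
\(|\lambda|\le n^{-1/2}\).  Inertia is additive under Schur complementation,
and the inertia of \(H'-\lambda\) is constant in this range.  Hence, in this
range, the eigenvalues of \(U+\sqrt t\,W\) agree with those of \(H_I-x_U\) up
to displacements \(o(1/n)\).

\proofstep{Step 2: Replacing the distant eigenvalues.}
Let \(\tilde U\) agree with \(U\) on \(I\) and have the entries \(r+k/n\),
\(1\le k\le|J|\), on \(J\).  Step~1 also applies to \(\tilde U\), with the same
\(H_I\).  It therefore suffices to study \(\tilde U+\sqrt t\,W\) at the energy
\(x=x_U-x_{\tilde U}=O(t/r)\).

For \(|x'|\le r/2\) and \(\eta_0\le\eta\le r^3\), the entries in \(J\)
contribute \(O(r)\) to the imaginary parts, so
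\(\Im m_{\tilde U}(x'+\ii\eta)=\pi+o(1)\).  The function
\(\Im m_{\tilde U}(\cdot+\ii\eta_0)\) is bounded above on \(\R\), and bounded
below on \([-r/2,r/2]\cup[2r,1/2]\).  By the Poisson formula, \(\tilde U\)
satisfies the hypothesis of Theorem~\ref{thm:LSY} with \(r/2\) in place of
\(r\).

It remains to identify the density.  For \(z\to x\) in the upper half-plane,
let \(\zeta=z+tm_{\tilde U,t}(z)\).  Taking imaginary parts gives
\(t\av{|\tilde U-\zeta|^{-2}}<1\).  Thus \(|\zeta-z|\le\sqrt t\).  Also
\(\Im\zeta>\eta_0\), since otherwise
\(\av{|\tilde U-\zeta|^{-2}}\ge1/\eta_0>1/t\).  It follows that
\(\rho_{\tilde U,t}(x)=1+o(1)\), and Theorem~\ref{thm:LSY} completes the proof.
\end{proof}

\subsection{Conclusion}

Let \(E=E_n\in\mathcal E_n\), and write \(M(t_1)=M'+\sqrt{t_1}\,W\).  The
matrix \(M'\) is admissible and independent of \(W\).  By
Proposition~\ref{prop:local}, with high probability the matrix
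\(U=\varrho(M'-E)\) satisfies the hypothesis of Lemma~\ref{lem:localDBM}, with
a deterministic \(o(1)\) error.  The time \(t=\varrho^2t_1\) lies in
\([n^{-1+3\eps},n^{-1+7\eps}]\).  The lemma holds along every sequence of such
matrices, and hence uniformly over them.  Conditioning on \(M'\) shows that
\(\E F(M(t_1))\) converges to the Laplace functional of \(\Sine\).
Proposition~\ref{prop:comparison} now gives the first assertion of
Theorem~\ref{thm:universality}.

For the second assertion, we may assume \(0\le\Phi\le1\).  Let \(\Phi_i\) be
the \(i\)th summand.  Fix a nonnegative \(\phi\in C_c(\R)\) with
\(\int\phi=1\), and put
\[
 \Sigma(E)=\sum_{i\le n-k}\phi\bigl(n\varrho_n(E)(\lambda_i-E)\bigr)\Phi_i .
\]
The Poisson formula gives \(|\varrho_n'|\le n^\eps\varrho_n\).  So
\(\varrho_n\) changes by a factor \(1+o(1)\) within distance
\(O(n^{-1+\theta})\) of any point.  Integrating each summand in \(E\), we
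obtain
\[
 \int_{\mathcal E_n}\varrho_n(E)\Sigma(E)\,dE\le(1+o(1))\,\frac1n\sum_i\Phi_i .
\]
By the first assertion, Fatou's lemma and the definition of the Palm law,
\[
 \liminf_n\inf_{E\in\mathcal E_n}\E\Sigma(E)\ge\E\Phi(\mathsf s_1,\dots,\mathsf s_k).
\]
Since \(\int_{\mathcal E_n}\varrho_n\to1\), this is also a lower bound for
\(\liminf\E\,n^{-1}\sum_i\Phi_i\).  The same argument for \(1-\Phi\) gives the
matching upper bound.  Theorem~\ref{thm:universality} follows.

\appendix
\numberwithin{equation}{section}

\section{Spherical harmonics and kernel matrices}\label{sec:appendix}

The following facts are classical \cite{DaiXu,Szego}.  For fixed \(d\ge3\), we
have \(N_l\asymp l^{d-2}\).  For an orthonormal basis \((Y_{lj})_j\) of
\(\mathcal H_l\), the addition formula states that
\(\sum_jY_{lj}(x)Y_{lj}(x')=N_lP_l(\ip x{x'})\).  By the Funk--Hecke formula,
the kernel \(k(\ip x{x'})\) acts on \(\mathcal H_l\) as multiplication by
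\(\int kP_l\,d\nu\).  We have \(|P_l|\le1\) on \([-1,1]\).  For \(l\ge1\) and
each fixed \(j\), uniformly for \(u\) in a compact subset of \((-1,1)\),
\begin{equation}\label{eq:gegenbauer}
 |P_l(u)|<1,\qquad P_l(u)=O(l^{-(d-2)/2}),\qquad P_l^{(j)}(u)=O(l^j).
\end{equation}
The last bound is Bernstein's inequality for polynomials.

\begin{appendixlemma}[Norm of a sampled kernel]\label{lem:kernel}
Let \(k\) be a bounded function on \([-1,1]\), and let
\(\mu=\sup_l|\int kP_l\,d\nu|\).  With probability at least
\(1-e^{-\log^2n}\),
\[
 \frac1n\bigl\|(k(u_{ij})\1_{\{i\ne j\}})_{i,j}\bigr\|
 \le C\Bigl(\mu+\frac{\|k\|_{L^2(\nu)}\log n}{\sqrt n}
 +\frac{\|k\|_\infty\log^2n}n\Bigr).
\]
\end{appendixlemma}

\begin{proof}
Let \(q=\log^2n\).  Rudelson's inequality \cite{Rudelson}, in its \(L^q\) form,
states that for at most \(n\) independent vectors \(x_j\) in a Hilbert space,
\begin{equation}\label{eq:rudelson}
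 \Bigl\|\,\bigl\|\textstyle\sum_jx_j\otimes x_j\bigr\|\,\Bigr\|_{L^q}
 \le2\bigl\|\textstyle\sum_j\E\,x_j\otimes x_j\bigr\|
 +Cq\,\bigl\|\max_j\|x_j\|^2\bigr\|_{L^q}.
\end{equation}
It follows from symmetrization and the noncommutative Khintchine inequality in
the span of the \(x_j\).

The matrix in the lemma is four times the average of its \(I\times I^c\) blocks
over all subsets \(I\).  It thus suffices to bound one such block in \(L^q\).
Given \((X_i)_{i\in I}\), its columns are independent.  Their second moment
matrix is the Gram matrix of the functions
\(k(\ip{X_i}\cdot)\in L^2(S^{d-1})\).  By \eqref{eq:rudelson} applied to these
functions, the norm of that Gram matrix is at most
\(2n\mu^2+Cq\|k\|_{L^2(\nu)}^2\) in \(L^q\).  By the scalar case of
\eqref{eq:rudelson}, the largest squared column norm is at most
\(C(n\|k\|_{L^2(\nu)}^2+q\|k\|_\infty^2)\) in \(L^q\).  Applying
\eqref{eq:rudelson} to the columns bounds the squared norm of the block by
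\(C(n^2\mu^2+qn\|k\|_{L^2(\nu)}^2+q^2\|k\|_\infty^2)\) in \(L^q\).  Markov's
inequality finishes the proof.
\end{proof}

\end{document}
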